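\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{On the number of prime knots and hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of prime knots with at most $n$ crossings is $\lambda^{n+o(n)}$ for a constant $\lambda$, and that the proportion of hyperbolic knots among them tends to $0$. Thus almost all prime knots are satellites.
\end{abstract}

\maketitle

\section{Introduction}

The number of prime knots grows exponentially with the crossing number: Ernst and Sumners \cite{ES} proved a lower bound, and Welsh \cite{Welsh} an upper bound, which Stoimenow \cite{Stoimenow} later improved. Sundberg and Thistlethwaite \cite{ST} found the exact growth rate of prime alternating links, and Chapman \cite{Chapman} showed that knot diagrams have a growth rate. For prime knots themselves, the existence of a growth rate has, as far as we know, remained open. We write $P_n$ for the number of prime knots with crossing number at most $n$, and record the two bounds that we need.

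\begin{prop}\label{prop:easy}
There is a constant $C$ such that $2^n/C\le P_n\le C^n$ for all $n\ge3$.
\end{prop}

\begin{proof}
The two-bridge knots give the lower bound \cite{ES}. The upper bound holds because there are only exponentially many planar maps with a given number of edges \cite{Tutte}.
\end{proof}

A second question is what a typical prime knot looks like. By Thurston's theorem \cite{Thurston}, it is a torus knot, a satellite or hyperbolic. Let $H_n$ be the number of hyperbolic knots with crossing number at most $n$. The tables of Hoste, Thistlethwaite and Weeks \cite{HTW} contain very few knots of the first two kinds:

\begin{table}[h]
\begin{center}
\begin{tabular}{|l||c|c|c|c|c|c|c|}
\hline
$n$ &4&6&8&10&12&14&16\\
\hline
prime &2&7&35&249&2977&59937&1701935\\
\hline
prime, not hyperbolic &1&2&4&6&7&13&32\\
\hline
\end{tabular}
\medskip
\end{center}
\caption{Knots with at most $n$ crossings, with mirror images identified.}
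\end{table}

It was long conjectured that $H_n/P_n\to1$ (see Adams \cite{Adams}). Malyutin \cite{Malyutin} showed that this is incompatible with the additivity of the crossing number, and Belousov and Malyutin \cite{BM} disproved it. Their result, the strongest that we know of, is that $\liminf H_n/P_n<1$. It leaves open what the proportion actually does, and even allows it to approach $1$ along a subsequence. We will answer both questions by showing that
$$P_n=\lambda^n e^{O(n^{2/3}\log n)}\qquad\text{and}\qquad H_n/P_n\le e^{-cn/\log n}$$
for constants $\lambda\ge2$ and $c>0$ and all large $n$. No assumption on the additivity of the crossing number is made.

The plan comes from the work of Czabarka, Sz\'ekely and Wagner \cite{CSW} on nonisomorphic subtrees of a tree. They pass to rooted trees, whose isomorphism classes satisfy a product inequality, and relate the two counts by cutting at a centroid. For a matching lower bound, they attach independent pieces to a backbone that can be recognized in the resulting subtree. Here tangles replace rooted trees, a short separating curve replaces the centroid, and the backbone is a planar frame whose vertices are made recognizable by a special tangle. We borrow three further ideas. Building prime knots from tangles goes back to Lickorish \cite{Lickorish}, and local satellite constructions are used in \cite{BM,Malyutin}. Inserting a pattern at many places is Kesten's method \cite{Kesten}. Counting hyperbolic spaces through short presentations and Mostow rigidity is done in \cite{BGLM}.

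Knots are tame, unoriented, and taken up to isotopy in $S^3$. Identifying mirror images would change our counts by a factor of at most $2$. A ball is \emph{trivial} if it meets the knot in a single unknotted arc. A nontrivial knot is prime if every sphere that meets it transversally in two points bounds a trivial ball. A \emph{$k$-string tangle} consists of $k$ disjoint arcs in a ball, with ends at $2k$ fixed points of the equator, up to isotopy relative to the boundary. It is \emph{locally trivial} if every ball that meets it in a single arc is trivial. Let $T_{n,k}$ be the number of locally trivial $k$-string tangles that have a diagram with at most $n$ crossings. The letter $C$ denotes a large absolute integer constant, not always the same one.

\section{The asymptotic order of $P_n$ and $H_n$}

The proof has four steps:
\begin{itemize}
\item Encode tangles by prime knots, at the cost of few additional crossings.
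\item Prove product inequalities between knots and tangles in both directions.
\item Deduce two-sided bounds on $P_n$.
\item Turn a typical hyperbolic knot into many different prime knots.
\end{itemize}
They are the four parts of Proposition~\ref{prop:main}, for which we need four lemmas.

We regard a knot or tangle as the singular locus of an orbifold with cone angle $\pi$; see \cite{BMP} for the terminology. The orbifold of a prime knot is irreducible. By the theorem of Bonahon and Siebenmann \cite{BS}, it has a \emph{characteristic splitting}, which is unique up to isotopy. This is a minimal family of disjoint incompressible tori and four-pointed spheres that cuts it into atoroidal or Seifert fibred pieces. We use the following standard consequence. Given disjoint hyperbolic suborbifolds with incompressible boundary, no two of whose boundary components are parallel, the splitting can be chosen to have all of them as pieces.

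A \emph{copy} of a tangle $M$ in a knot $K$ is a ball $B$ such that $(B,B\cap K)$ is homeomorphic to $M$.

\begin{lemma}\label{lem:marker}
There is a $2$-string tangle $M$ with the following properties.
\begin{enumerate}
\item[1.] $M=Y\cup E$, where $E$ is a trefoil exterior that misses the strings and $Y$ is a hyperbolic orbifold of finite volume bounded by $\partial M$ and $\partial E$.
\item[2.] No hyperbolic knot contains a copy of $M$.
\item[3.] A knot with at most $n$ crossings contains at most $Cn$ disjoint copies of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent the Borromean rings by three ellipses centred at the origin in the coordinate planes. The half-turn about the $z$-axis preserves each of them and acts isometrically on their hyperbolic complement. The quotient of $S^3$ is again $S^3$. The neighbourhoods of the two ellipses that meet the axis become balls $B_1,B_2$. That of the third becomes an unknotted solid torus that links the axis once. Let $W$ be the complementary solid torus.

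Outside the two balls, the axis consists of an arc from $B_1$ to itself, an arc from $B_2$ to itself, and two arcs from $B_1$ to $B_2$. Infinitely many rational tangles can be put into $B_1$ without creating a closed component. By the hyperbolic Dehn filling theorem for orbifolds \cite{DM}, we can choose one for which $Y=W\setminus\operatorname{int}B_2$ is hyperbolic. Re-embed $W$ in $S^3$ as a tubular neighbourhood of a trefoil with exterior $E$, and put $M=Y\cup E$.

Suppose that $K$ contains a copy of $M$. Then $K$ lies in the solid torus complementary to $E$, where it differs from the axis only inside two balls. So its winding number is odd, and $\partial E$ is incompressible in the exterior of $K$. If $K$ were hyperbolic, this torus would be boundary parallel, and the exterior of $K$ would be that of a trefoil, which is absurd.

Disjoint copies of $M$ give disjoint incompressible tori, no two of which are parallel, since $K$ lies between them. The exterior of $K$ can be triangulated with $O(n)$ tetrahedra, so the last statement follows from Kneser--Haken finiteness \cite{Jaco}.
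\end{proof}

For a prime knot $K$, let $b(K)$ be the number of copies $Y\cup E$ of $M$ in which $Y$ and $E$ are pieces of the characteristic splitting. These copies have disjoint interiors, so $b(K)\le Cn$ if $K$ has at most $n$ crossings.

A \emph{spatial graph} $\Gamma$ consists of disjoint balls in $S^3$, its \emph{vertices}, and disjoint arcs outside them, its \emph{edges}. Each vertex is parametrized by the standard ball with four marked points on the equator, and the edges join the marked points in pairs. Spatial graphs are taken up to orientation-preserving homeomorphisms that respect the parametrizations. In a diagram, the vertices appear as standard discs. We call $\Gamma$ \emph{prime} if the underlying $4$-regular multigraph is connected and the following holds: every sphere that avoids the vertices and meets the edges in at most two points bounds a ball that contains no vertex and meets $\Gamma$ in an unknotted arc or not at all.

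\begin{lemma}\label{lem:insert}
To each prime spatial graph $\Gamma$ with $j\ge3$ vertices one can assign a prime knot $\Gamma^*$ such that the following hold.
\begin{enumerate}
\item[1.] If $\Gamma$ has a diagram with $n$ crossings, then $\Gamma^*$ has one with at most $n+Cj$.
\item[2.] A prime knot $K$ equals $\Gamma^*$ for at most $C^j\binom{b(K)}{j}$ such graphs with $j$ vertices.
\item[3.] If some filling of the vertices of $\Gamma$ by tangles is a hyperbolic knot, then $b(\Gamma^*)=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By adding crossings next to $\partial M$, fix three tangles homeomorphic to $M$ that realize the three pairings of the endpoints. Choose an Euler circuit of $\Gamma$ and fill each vertex with the version of $M$ that follows the circuit. The result is a knot $\Gamma^*$, and the first statement is clear.

The orbifold outside the vertices is irreducible because $\Gamma$ is prime. We check that its boundary is incompressible. Every sphere meets the edges an even number of times. Hence a compressing disc at a vertex $v$ would miss the edges and split the marked points of $v$ into two pairs. It would cut the complement of $v$ into two balls, each bounded by a sphere that meets the edges twice. By primeness neither ball contains a vertex, contrary to $j\ge3$.

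The orbifolds $Y$ and $E$ are also irreducible with incompressible boundary. So the orbifold of $\Gamma^*$ is irreducible, and all the gluing surfaces are incompressible in it. In particular, $\Gamma^*$ is prime. Since $j\ge3$, no two of these surfaces are parallel. Thus the inserted balls are among the $b(\Gamma^*)$ copies of $M$ in the characteristic splitting.

To recover $\Gamma$ from $K=\Gamma^*$, we choose $j$ of the $b(K)$ copies. For each, we choose the version of $M$ and a parametrization of the four-pointed boundary sphere up to isotopy. Two parametrizations for the same version differ by a map that extends over $Y$. By Mostow--Prasad rigidity, only finitely many mapping classes of the four-pointed sphere do so. This proves the second statement.

Any further copy of $M$ in the splitting lies outside the vertices, and therefore survives in every filling of them. The third statement now follows from Lemma~\ref{lem:marker}.
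\end{proof}

Call a crossing of an oriented knot diagram \emph{inessential} if the Wirtinger generators that meet there are all equal in the knot group, and \emph{essential} otherwise. Every diagram of a nontrivial knot has an essential crossing, since its group is not cyclic.

\begin{lemma}\label{lem:essential}\
\begin{enumerate}
\item[1.] Suppose that a simple closed curve cuts a diagram of a prime knot into two tangles. If one contains an essential crossing, then the other is locally trivial.
\item[2.] At most $C^z$ prime knots have a diagram with at most $z$ essential crossings.
\end{enumerate}
\end{lemma}

\begin{proof}\
\begin{enumerate}
\item[1.] Suppose that a ball in the second tangle contains a knotted arc. Its complement is then a trivial ball that contains the first tangle. The group of a trivial ball is infinite cyclic, so all crossings inside it are inessential.
\item[2.] Contract every component of the subgraph induced by the inessential crossings to a point. We obtain a connected planar map with at most $4z$ edges. Record which vertices are essential crossings, their over-strands, and the directions of the edges. There are at most $C^z$ possible outcomes \cite{Tutte}. Each determines the knot group: take one generator per edge, impose the Wirtinger relations at the essential crossings, and equate all generators at each other vertex. A prime knot is determined by its group up to mirror image \cite{GL,Whitten}.\qedhere
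\end{enumerate}
\end{proof}

The last lemma shows that a typical hyperbolic knot offers many different places for a new vertex. For each hyperbolic knot $K$, fix an orientation and a minimal diagram, with $N$ crossings say. Cut every edge of the diagram at its midpoint into two \emph{segments}, and choose one midpoint $p$ as a base point. Let $\mu$ and $\ell$ be the meridian and the longitude at $p$ in the knot group $\pi_K$.

For a segment $s$, let $u_s\in\pi_K$ be the loop that descends from above the diagram to $s$, runs backwards along the top of the knot to $p$, and ascends again. The Wirtinger generator of $s$ is $u_s\mu u_s^{-1}$, and $u_s=1$ for the segment that starts at $p$. The element $u_s$ does not change when we pass over a crossing or through a midpoint other than $p$. When we pass from $e$ to $e'$ under a segment $f$, we have
\begin{equation}\label{eq:wirt}
u_{e'}=u_f\,\mu^{\pm1}u_f^{-1}u_e,
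\end{equation}
where the sign is given by the crossing.

A \emph{chord} is an arc across a face, directed from a segment $s$ to a segment $t$. Its \emph{class} is the double coset $\langle\mu\rangle u_s^{-1}u_t\langle\mu\rangle$. This is the class of the loop that runs from $p$ forwards along the knot, crosses the chord, and runs backwards along the knot to $p$. In particular, it can be read off from the knot, the point $p$ and the chord, without reference to the diagram. We call a chord \emph{bad} if its class is $\langle\mu\rangle$ or $\langle\mu\rangle\ell^{\pm1}$, and \emph{good} otherwise. A chord inside a trivial ball can be homotoped onto the boundary of a tubular neighbourhood of the arc in that ball, so it is bad.

Every face is bounded by $k\ge4$ segments $t_1,\dots,t_k$, in this cyclic order. We call the triples $(t_1,t_i,t_{i+1})$ with $2\le i<k$ \emph{triangles}; there are fewer than $8N$ in total. Represent each triangle by three chords that join its segments in pairs. We draw them so that all chords are disjoint, and so that the two endpoints that a triangle has on any of its segments are consecutive along the knot among all endpoints. The \emph{type} of a triangle is the ordered triple of the classes of its chords.

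\begin{lemma}\label{lem:types}
For $q\ge2$, at most $q^{Cq}$ hyperbolic knots have at most $q$ different types of triangles.
\end{lemma}

\begin{proof}
Consider the plane multigraph whose vertices are the segments and whose edges are the sides of the triangles. Its regions are the triangles, a quadrilateral around each crossing, and a digon around each midpoint. Take a generator $\mu$ and a generator $x_{st}$ for each directed edge, subject to $x_{st}x_{ts}=1$ and the following relations:
\begin{itemize}
\item $x_{rs}x_{st}=x_{rt}$ for each triangle $(r,s,t)$;
\item $x_{st}=1$ for both edges of each digon other than the one around $p$;
\item $x_{fe}=x_{f'e}$, $x_{fe'}=x_{f'e'}$ and $x_{fe'}=\mu^{\pm1}x_{fe}$ for each crossing with over-segments $f,f'$ and under-segments $e,e'$, where the sign is as in \eqref{eq:wirt}.
\end{itemize}
These relations hold in $\pi_K$ for $x_{st}=u_s^{-1}u_t$. Conversely, they make the product around every region except the digon at $p$ trivial. In the group that they define, we can therefore write $x_{st}=\bar u_s^{-1}\bar u_t$, with $\bar u_s=1$ on the first segment. The $\bar u_s$ obey the same recursion as the $u_s$. So the elements $\bar u_s\mu\bar u_s^{-1}$ generate the group and satisfy the Wirtinger relations of the knot cut open at $p$, which present $\pi_K$. It follows that we have a presentation of $\pi_K$.

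Now add the relation $\mu^4=1$ and call the resulting group $G$. Each class has at most $16$ images in $G$. Hence the generators take $O(q)$ values in $G$, and the triangles give at most $16^3q$ triples of values. Identify generators with equal values and discard repeated relations. We are left with a presentation of $G$ with $O(q)$ generators and $O(q)$ relations of length at most $4$. There are at most $q^{Cq}$ such presentations.

The group $G$ is the fundamental group of the orbifold with cone angle $\pi/2$ along $K$. For every hyperbolic knot, this orbifold is hyperbolic, by the orbifold theorem \cite{BP,CHK}. By Mostow rigidity, $G$ therefore determines $K$ up to mirror image.
\end{proof}

\begin{prop}\label{prop:main}
There are constants $\theta\in(0,1/2)$ and $\lambda\ge2$ for which the following hold.
\begin{enumerate}
\item[1.] $T_{n,k}\le(n+k)^{Ck}P_{n+Ck}$ for all $n\ge0$ and $k\ge2$.
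\item[2.] $P_a^{\,r}\le T_{ra,2r}$ for all $a\ge3$ and $r\ge1$. For every large $n$, there are $a\in[\theta n,(1-\theta)n]$ and $2\le k\le C\sqrt n$ such that $P_n\le n^2\,T_{a,k}T_{n-a,k}$.
\item[3.] $\lambda^ne^{-Cn^{2/3}\log n}\le P_n\le n^C\lambda^n$ for all large $n$.
\item[4.] $H_n\le\lambda^ne^{-n/(C\log n)}$ for all large $n$.
\end{enumerate}
\end{prop}

\begin{proof}\
\begin{enumerate}
\item[1.] Draw a locally trivial $k$-string tangle $T$ in a disc. Around the disc draw two concentric cycles $v_1\dots v_{2k}$ and $v'_1\dots v'_{2k}$, and join each $v_i$ to $v_i'$. This gives a prism, which is $3$-connected. Double the edges $v'_{2i-1}v'_{2i}$, and call the resulting plane graph the \emph{frame}. Attaching the $i$-th end of $T$ to $v_i$ gives a spatial graph $\Gamma(T)$ with $4k$ vertices and no new crossings. Let $\Delta$ be the disc in the projection sphere that is bounded by $v_1\dots v_{2k}$ and contains the frame. The ball of $T$ is the complement of a regular neighbourhood of the union of $\Delta$ and the vertices.

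We first show that $\Gamma(T)$ is prime. A sphere $\Sigma$ that meets the edges at most twice cannot separate the vertices of the prism. So it bounds a ball $B$ without vertices, which meets $\Gamma(T)$ in at most one arc. If this arc belongs to the frame, then it lies on an unknotted cycle and is unknotted.

Otherwise $\Sigma$ misses the frame and meets $\Delta$ in circles. Take a circle that is innermost in $\Delta$. It does not separate the two points of $\Sigma\cap\Gamma(T)$, since no sphere meets the edges exactly once. The exterior of the connected graph $\Gamma(T)$ is irreducible, so the circle can be removed by an isotopy of $\Sigma$. When no circles remain, $B$ can be isotoped into the ball of $T$, and is therefore trivial.

Next we show that $\Gamma(T)$, with its vertices labelled, determines $T$. Let $h$ be a homeomorphism that takes $\Gamma(T)$ to $\Gamma(T')$ and is the identity on every vertex. After an isotopy, $h$ fixes each edge $e$ of the frame and twists its tubular neighbourhood by some number $t_e$ of full turns. A cycle of the frame has linking number $0$ with its vertical push-off, and $h$ preserves linking numbers. So the $t_e$ sum to $0$ along every cycle.

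The ends of an edge $e$ of the prism are joined by two further internally disjoint paths. If their sums are $t'$ and $t''$, then $t_e+t'=t_e+t''=t'+t''=0$, and hence $t_e=0$. The same then follows for the doubled edges. Thus we may assume that $h$ is the identity near the frame. The rest of $\Delta$ consists of discs, and their images under $h$ have the same boundaries. Since the exterior of $\Gamma(T')$ is irreducible, a further isotopy makes $h$ the identity near $\Delta$. It follows that $T=T'$.

By Lemma~\ref{lem:insert}, the prime knot $K=\Gamma(T)^*$ has at most $n+Ck$ crossings. It arises from at most $(4k)!\,C^{4k}\binom{b(K)}{4k}$ graphs with labelled vertices. Since $b(K)=O(n+k)$, the inequality follows.

\item[2.] For each prime knot with at most $a$ crossings, remove a small disc around an essential crossing of a minimal diagram. What remains is a $2$-string tangle that determines the knot and is locally trivial by Lemma~\ref{lem:essential}. Place $r$ such tangles side by side. Each of them can be recovered from the resulting $2r$-string tangle by deleting the other strings. This also shows that the result is locally trivial, and the first inequality follows.

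For the second, choose $\theta>0$ so small that at most $(3/2)^n$ prime knots have a diagram with at most $3\theta n$ essential crossings. This is possible by Lemma~\ref{lem:essential}. For large $n$, at least $P_n/2$ knots remain by Proposition~\ref{prop:easy}. Take a minimal diagram of one of them. It has no nugatory crossing, and by primeness no $2$-edge cut. So its dual is a simple $2$-connected plane graph with at most $n+2$ vertices, all of whose faces are quadrilaterals.

Miller's theorem \cite{Miller} states that a $2$-connected plane graph with $m$ vertices, faces of bounded size, and face weights that sum to $1$ and are at most $2/3$ each, has a simple cycle of length $O(\sqrt m)$ with weight at most $2/3$ on either side. Distribute the weight equally over the essential crossings. We obtain a curve that cuts the diagram into two $k$-string tangles, where $2\le k\le C\sqrt n$. Each of them contains at least $\theta n$ essential crossings, so both are locally trivial by Lemma~\ref{lem:essential}. Together they determine the knot. If the first has $a$ crossings, then the second has at most $n-a$. There are $O(n^{3/2})$ pairs $(a,k)$, and we take the one that occurs most often.

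\item[3.] Put $f(n)=\log P_n$, $\psi(n)=\sqrt n\log n$ and $\log\lambda=\limsup f(n)/n$. Proposition~\ref{prop:easy} gives $2\le\lambda<\infty$. By the first two parts, we can fix $C$ such that
\begin{equation}\label{eq:super}
rf(a)\le f\big(r(a+C)\big)+Cr\log(ra)
\end{equation}
for $a\ge3$ and $r\ge1$, and such that for every large $n$ there is an $a\in[\theta n,(1-\theta)n]$ with
\begin{equation}\label{eq:sub}
f(n)\le f(a+d)+f(n-a+d)+C\psi(n),\qquad d=\lfloor C\sqrt n\rfloor.
\end{equation}

Apply \eqref{eq:super} with $r=2$ along the sequence $n_0=n$, $n_{i+1}=2(n_i+C)$. Since $n_i\le2^i(n+2C)$, we get $f(n)\le2^{-i}f(n_i)+O(\log n)$, uniformly in $i$. Letting $i\to\infty$ gives the upper bound.

For the lower bound, let $m$ be large and $L=\lfloor m^{2/3}\rfloor$. For $\theta L\le a\le L$, apply \eqref{eq:super} with $r=\lfloor m/(a+C)\rfloor$. Since $f$ is nondecreasing and $f(m)=O(m)$, we find
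$$f(a)/a\le f(m)/m+O(m^{-1/3}).$$
Choose $\eta>0$ with $\sqrt\theta+\sqrt{1-\theta}>1+\eta$, and let $A=(C+1)/\eta$. Then there is a number $\sigma=f(m)/m+O(m^{-1/3}\log m)$ such that
\begin{equation}\label{eq:induction}
f(n)\le\sigma n-A\psi(n)
\end{equation}
for $\theta L\le n\le L$.

We extend \eqref{eq:induction} to all $n>L$ by induction. Both arguments on the right of \eqref{eq:sub} lie in $[\theta L,n)$, and
$$\psi(a+d)+\psi(n-a+d)\ge\big(\sqrt a+\sqrt{n-a}\,\big)\log(\theta n)\ge(1+\eta)\psi(n).$$
As $\sigma$ is bounded, we also have $2\sigma d\le\psi(n)$. Therefore
$$f(n)\le\sigma n+\big(1+C-A(1+\eta)\big)\psi(n)=\sigma n-A\psi(n),$$
as required. It follows that $\log\lambda\le\sigma$, that is, $f(m)\ge m\log\lambda-O(m^{2/3}\log m)$.

\item[4.] Let $q=\lfloor\varepsilon n/\log n\rfloor$. By Lemma~\ref{lem:types}, we can fix $\varepsilon>0$ so that, for large $n$, at most $(3/2)^n$ hyperbolic knots have at most $q+27$ types. Consider any other hyperbolic knot $K$ with at most $n$ crossings. At most $27$ types involve only bad chords. So we can fix $q$ triangles of different types, each with at least one good chord.

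Let $S$ be a set of $j\ge3$ of these triangles. Replace a thin neighbourhood of each good chord of each triangle in $S$ by a vertex. We parametrize the vertices so that the two strands and the directed chord are always in the same standard position. This gives a spatial graph $\Gamma(K,S)$ with between $j$ and $3j$ vertices and at most $n$ crossings. It determines $K$ together with the chosen chords, up to homeomorphism. It is prime, because $K$ is prime and no good chord lies in a trivial ball. By Lemma~\ref{lem:insert}, $\Gamma(K,S)^*$ is a prime knot with at most $n+Cj$ crossings. By the second and third parts of that lemma, each prime knot arises from at most $C^j$ of these graphs.

It remains to bound the number of sets $S$ that give the same graph. Decorate the graph with the following information:
\begin{itemize}
\item the orientation of $K$ and the edge that contains $p$;
\item the partition of the chords into triangles, and the position of each chord in its triangle;
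\item the classes of the omitted bad chords.
\end{itemize}
Two chords of the same triangle have consecutive endpoints, so the partition is specified by a set of edges of the graph. Thus there are at most $C^j$ decorations.

Suppose that $S$ and $S'$ give the same decorated graph. Then there is a homeomorphism of $(S^3,K)$ that preserves both orientations, fixes $p$, and takes the good chords of $S$ to those of $S'$. It induces an automorphism $\varphi$ of $\pi_K$ that fixes $\mu$ and $\ell$ and takes the types of $S$ to those of $S'$. As our $q$ triangles have different types, $S$ and $\varphi$ determine $S'$.

If all classes in $S$ lie in $\langle\mu,\ell\rangle$, then $S'=S$. Otherwise, fix a chord of $S$ whose class contains an element $g\notin\langle\mu,\ell\rangle$. Let $\pi_K$ act on upper half-space, with $\langle\mu,\ell\rangle$ as the stabilizer of $\infty$. By Mostow--Prasad rigidity, $\varphi$ is conjugation by an isometry. This isometry commutes with $\mu$ and $\ell$, so it is a translation $z\mapsto z+\tau$, and
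$$\varphi(g)(\infty)=g(\infty)+\tau.$$
The class of $\varphi(g)$ therefore determines $\tau$ modulo the translation $\mu$, and with it the action of $\varphi$ on all classes. This class belongs to one of fewer than $24n$ chords, so there are at most $24n$ possibilities for $S'$.

Counting the pairs $(K,S)$, we obtain for a fixed constant $C$ that
$$\big(H_n-(3/2)^n\big)\binom qj\le24n\,C^jP_{n+Cj}.$$
We now use $\binom qj\ge(q/j)^j$ and the upper bound of the third part:
$$H_n\le(3/2)^n+n^{O(1)}\lambda^n\Big(\frac{C\lambda^Cj}{q}\Big)^j.$$
For $j=\lfloor q/(eC\lambda^C)\rfloor$, the last factor is at most $e^{-j}$. Since $j$ is of order $n/\log n$ and $\lambda\ge2$, the proof is complete.\qedhere
\end{enumerate}
\end{proof}

We can now state the main result.

\begin{theo}
The limit $\lambda=\lim_{n\to\infty}P_n^{1/n}$ exists, and $P_n=\lambda^ne^{O(n^{2/3}\log n)}$. There is a constant $c>0$ such that $H_n/P_n\le e^{-cn/\log n}$ for all large $n$. In particular, the proportion of satellites among the prime knots with at most $n$ crossings tends to $1$.
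\end{theo}

\begin{proof}
The first two statements follow from parts 3 and 4 of Proposition~\ref{prop:main}, because $n^{2/3}\log n=o(n/\log n)$. A prime knot that is neither hyperbolic nor a satellite is a torus knot. Only $O(n^2)$ torus knots have at most $n$ crossings, since their genus is then at most $n/2$.
\end{proof}

\begin{rem}
The tangle $M$ has two roles. Its hyperbolic part $Y$ makes the vertices of the frame recognizable, and its trefoil part $E$ keeps it out of all hyperbolic knots. For an arbitrary prime knot, we would have to tell the new copies of $M$ from the old ones. The factor $\binom{b(K)}{j}$ that this costs can cancel the gain $\binom qj$ in the last step.
\end{rem}

\begin{rem}
Our results concern knots with \emph{at most} $n$ crossings, as do the conjecture in \cite{Adams} and the theorem in \cite{BM}. We have not proved a lower bound of the form $\lambda^{n-o(n)}$ for every individual crossing number, nor determined $\lambda$. The factor $\log n$ in the bound on $H_n/P_n$ comes from Lemma~\ref{lem:types} and may well be unnecessary, which suggests the following question:
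\begin{center}
Is $\limsup_{n\to\infty}H_n^{1/n}$ strictly smaller than $\lambda$?
\end{center}
\end{rem}

\end{document}
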